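\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\del}}
\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\supp}{supp}

\title{On potentials for $d$-bounded K\"ahler and taming forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complete K\"ahler manifold $(X,\omega)$ with $d$-bounded K\"ahler form carries a negative plurisubharmonic function $\psi$ such that $i\del\delbar\psi\geq\kappa|\psi|\omega$ for some $\kappa>0$. No curvature bound or group action is assumed. We then consider the question of Hind and Tomassini whether a complete metric coming from a $d$-bounded taming form is comparable to a $d$-bounded K\"ahler metric. As posed, the answer is negative, already on the bidisc. Under bounded geometry it is positive for all complex surfaces and, in every dimension, for pseudoconvex manifolds and for coverings of compact manifolds. The K\"ahler metric we find has a proper potential with bounded gradient, so these manifolds are Stein.
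\end{abstract}

\maketitle

\section{Introduction}
There are two classical conditions under which the $L_2$-cohomology of a complete K\"ahler manifold $(X,\omega)$ is concentrated in the middle degree. Donnelly and Fefferman \cite{DF} use a potential of $\omega$ with bounded gradient. Gromov \cite{G} asks only that $\omega$ be $d$-bounded, that is, the differential of a bounded $1$-form. The second condition often holds for topological reasons, for instance on the universal covering of a compact K\"ahler manifold with the homotopy type of a closed negatively curved manifold. On the other hand it does not come with any plurisubharmonic function. In the absence of a compact quotient, even the existence of an $L_2$ holomorphic form was established only recently, by Chen and Wu \cite{CW}.

Hind and Tomassini \cite{HT} showed that Gromov's vanishing theorem fails for almost K\"ahler manifolds. They then asked what happens if one keeps integrability and gives up compatibility: {\em if a $d$-bounded symplectic form tames a complex structure and the associated Hermitian metric $g$ is complete, is there a $d$-bounded K\"ahler metric uniformly comparable to $g$?} The two compact problems which motivated them have since been solved. These are Donaldson's question in real dimension four \cite{O1} and the Streets--Tian conjecture, proved by Chen and Zheng \cite{CZ}.

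In this paper we construct potentials from bounded primitives. We prove (Theorem \ref{main}) that every complete $d$-bounded K\"ahler manifold has a negative plurisubharmonic function $\psi$ with $i\del\delbar\psi\geq\kappa|\psi|\omega$, $\kappa>0$. Hence $\varphi=-\log(-\psi)$ satisfies
$$
i\del\delbar\varphi\ \geq\ \kappa\,\omega+i\del\varphi\wedge\delbar\varphi
$$
in the sense of currents. Thus Gromov's condition always yields a potential of Donnelly--Fefferman type, possibly singular. The same theorem applies to taming forms under a mild convexity assumption.

For the question of \cite{HT} we obtain the following. Suppose that $g$ has bounded geometry, in the weak sense of Definition \ref{charts}, and that the taming form is bounded. Then the answer is positive if and only if $X$ has a smooth plurisubharmonic exhaustion. This condition holds automatically for surfaces, for K\"ahler forms and for coverings of compact tamed manifolds (Theorem \ref{comparable} and Corollary \ref{covers}). In these cases $X$ is Stein, and its Bergman and K\"ahler--Einstein metrics are comparable to $g$. Such comparisons were known under negative curvature assumptions \cite{WY}, and for the Bergman metric of domains on which a suitable potential is given \cite{Z}. In particular the universal covering of a K\"ahler hyperbolic manifold is Stein. This is a case of the Shafarevich conjecture, which holds for projective manifolds with linear fundamental group \cite{EKPR} and fails in general \cite{O2}.

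Neither bounded geometry nor $d$-boundedness can be dropped. Without the first, the answer is negative on the bidisc (Theorem \ref{bidisc}). Without the second it is negative on $\C^2$ (Example \ref{plane}), so the theorem of Chen and Zheng has no uniform version for open manifolds.

The idea of the proof is the following. The obstructions to the existence of $\psi$ are positive currents which need not be closed, while a primitive of the symplectic form gives information only about closed currents. We pass from the first kind to the second by solving a Monge--Amp\`ere equation whose right hand side is the mass density of the given current. The duality is of the type used by Lamari \cite{La}. The choice of right hand side and the inequality \eqref{trace} come from the work of Chiose \cite{Ch} and Popovici \cite{P} on compact manifolds.

Section 2 collects notation and known results. In Section 3 we state Theorem \ref{main} and prove it in the presence of an exhaustion, and in Section 4 we treat arbitrary complete K\"ahler manifolds. Comparable K\"ahler metrics are constructed in Section 5, and Section 6 contains the counterexamples. One case of the problem remains open.

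\medskip
\noindent{\bf Question.} {\em Are the equivalent conditions of Theorem \ref{comparable} always satisfied in complex dimension at least three?}

\section{Preliminaries}
Throughout, $X$ is a connected complex manifold of complex dimension $n\geq2$. We put $d^c=\frac i2(\delbar-\del)$, so that $dd^c=i\del\delbar$. A real $2$-form $\Omega$ {\em tames} the complex structure if
$$
\Omega=\omega+\alpha+\overline\alpha,
$$
with $\omega$ a positive $(1,1)$-form and $\alpha$ of type $(2,0)$. We denote by $g$ the Hermitian metric with fundamental form $\omega$. All norms refer to $g$. Forms of top degree are identified with functions by dividing by $\omega^n$, and functions are integrated against $\omega^n$. Two metrics are {\em comparable} if each is at most a constant times the other.

\begin{definition}\label{charts}
The manifold $(X,g)$ has {\em uniform charts} if there is $\Lambda\geq1$ with the following property. Every point is the centre of a holomorphic chart onto $\{|z|<5\}\subset\C^n$ in which $\Lambda^{-1}g_0\leq g\leq\Lambda g_0$, where $g_0$ is the Euclidean metric.
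\end{definition}

Coverings of compact Hermitian manifolds have uniform charts. If $(X,g)$ has uniform charts then it is complete. A maximal separated set $\{x_j\}$ gives charts $z_j$ such that the sets $\{|z_j|<1\}$ cover $X$ and the sets $\{|z_j|<4\}$ have bounded multiplicity. By the Cauchy estimates there is a subordinate partition of unity $\{\chi_j\}$ with $d\chi_j$ and $dd^c\chi_j$ uniformly bounded. A small multiple $\rho$ of $\sum_j\mathrm{dist}(x_0,x_j)\chi_j$ is then a smooth exhaustion with
\begin{equation}\label{rho}
dd^c\rho\geq-\omega .
\end{equation}

We will use the following theorem of Guan and Li \cite[Theorem 1.1]{GL}.

\begin{theorem}\label{dirichlet}
Let $(D,\omega)$ be a compact Hermitian manifold with smooth non-empty boundary, $b$ a smooth real $(1,1)$-form and $F$ a smooth positive function on $D\times\R$. Suppose that a smooth function $\underline u$ vanishes on $\del D$ and satisfies $b+dd^c\underline u>0$ and $(b+dd^c\underline u)^n\geq F(x,\underline u)$. Then there is $u\in C^\infty(D)$, vanishing on $\del D$, with $b+dd^cu>0$ and $(b+dd^cu)^n=F(x,u)$.
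\end{theorem}

We also use the Bedford--Taylor calculus of locally bounded plurisubharmonic (psh) functions \cite{BT1,BT2}. It includes integration by parts, the Cauchy--Schwarz and Chern--Levine--Nirenberg inequalities, the comparison principle, continuity of wedge products under monotone and uniform limits, and their locality in the plurifine topology. We write $\tau_\ac$ for the absolutely continuous part of a positive current $\tau$.

\begin{lemma}\label{ac}
Let $\tau$ be a closed positive $(1,1)$-current with bounded local potentials. Then $\tau^k\wedge\omega^{n-k}\geq\tau_\ac^k\wedge\omega^{n-k}$. If $\tau^n\geq F\omega^n$ for a bounded function $F\geq0$, then $\tau_\ac^n\geq F$ almost everywhere.
\end{lemma}
\begin{proof}
Local convolutions $\tau_\varepsilon$ converge to $\tau_\ac$ almost everywhere, and $\tau_\varepsilon^k\to\tau^k$ weakly. So Fatou's lemma gives the first statement. For the second, let $H$ be a constant positive $(1,1)$-form in a chart. The mixed Monge--Amp\`ere inequality \cite{Di} states that $\tau\wedge H^{n-1}\geq F^{1/n}(H^n)^{(n-1)/n}$. Take absolutely continuous parts and optimize over a countable dense set of forms $H$.
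\end{proof}

\section{Taming forms and the Monge--Amp\`ere equation}

\begin{theorem}\label{main}
Let $\Omega=d\theta$ tame the complex structure of $X$, with $|\theta|\leq A$ and $|\Omega|\leq A$. Assume one of the following:
\begin{itemize}
\item[i)] $\Omega=\omega$ is K\"ahler and $g$ is complete;
\item[ii)] there are a smooth exhaustion $\rho$ and a smooth closed semipositive $(1,1)$-form $\beta$, possibly zero, with $dd^c\rho\geq-\beta$;
\item[iii)] $n=2$ and there is a smooth exhaustion $\rho$ with $dd^c\rho\geq-\omega$.
\end{itemize}
Then there is a psh function $\psi<0$ in $L_{n+1}(X)$ such that
\begin{equation}\label{eigen}
dd^c\psi\geq\kappa|\psi|\,\omega ,
\end{equation}
where $\kappa>0$ depends only on $n$ and $A$.
\end{theorem}

By Stokes' theorem $X$ is not compact. In Sections 3 and 4, $C$ denotes a positive constant depending only on $n$ and $A$. We fix a closed coordinate ball $K\subset X$. Constants $C_K$ may depend also on $K$ and on the data of the theorem. A {\em test form} is a smooth, compactly supported, semipositive $(n-1,n-1)$-form. The theorem will be derived from the next statement, in which $C$ and $C_K$ do not depend on $T$ or $M$.

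\begin{prop}\label{test}
Under the assumptions of Theorem \ref{main}, let $T$ be a test form, $f=T\wedge\omega$ and $M\geq1$. Then there are a bounded measurable function $v\geq0$ and a measurable semipositive $(1,1)$-form $\tau$ such that, with $E=\int vf$,
\begin{itemize}
\item[(1)] $\tau^n\geq f$ almost everywhere on $\{v\leq M\}$;
\item[(2)] $\int\tau\wedge T\leq1-\int v\,dd^cT$;
\item[(3)] $\int v^{n+1}+\int v^2\,\tau^{n-1}\wedge\omega\leq C(1+E)$;
\item[(4)] $\int_K\tau^{n-1}\wedge\omega\leq C_K(1+E)$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\kappa=1/(2nC)$, with $C$ as in (3), and let $q=(n+1)/n$. For a test form $T$ put $PT=dd^cT+\kappa\,T\wedge\omega$, and let $(PT)_-\geq 0$ be the negative part of this function. We claim that
\begin{equation}\label{dual}
\int_KT\wedge\omega\leq C'\,\|(PT)_-\|_{L_q},
\end{equation}
with $C'$ independent of $T$. By homogeneity it is enough to bound the left hand side when $\|(PT)_-\|_{L_q}\leq1$.

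Apply Proposition \ref{test}. Since $E\leq\|v\|_{L_{n+1}}\|f\|_{L_q}$, (3) bounds $\|v\|_{L_{n+1}}$ independently of $M$. We may therefore choose $M$ so large that $\int_{\{v>M\}}(1+v)f\leq1$. Diagonalizing $\omega$ with respect to $\tau$ at points where $\tau>0$, we see that
\begin{equation}\label{trace}
\tau^n\cdot(T\wedge\omega)\leq n\,(\tau\wedge T)\,(\tau^{n-1}\wedge\omega).
\end{equation}
Set $J=\int\tau\wedge T$. By (1), \eqref{trace} and the Cauchy--Schwarz inequality, every function $h\geq0$ satisfies
\begin{equation}\label{cs}
\Big(\int_{\{v\leq M\}}hf\Big)^2\leq nJ\int h^2\,\tau^{n-1}\wedge\omega .
\end{equation}
For $h=v$ this gives $\max(E-1,0)^2\leq nCJ(1+E)$, and hence $J\geq2\kappa(E-3)$. On the other hand, by (2) and (3),
$$
J\leq1+\kappa E-\int v\,PT\leq1+\kappa E+\big(C(1+E)\big)^{1/(n+1)} .
$$
Thus $E$ and $J$ are bounded in terms of $n$ and $A$. Now take for $h$ in \eqref{cs} the characteristic function of $K$ and use (4). This bounds $\int_Kf$ and proves \eqref{dual}.

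The set $\mathcal K=\{\psi\leq0:\|\psi\|_{L_{n+1}}\leq C'\}$ is convex and weakly compact. By \eqref{dual}, for each test form $T$ some $\psi\in\mathcal K$ satisfies $\int\psi\,PT\geq\int_KT\wedge\omega$. By the minimax theorem \cite{F}, a single $\psi\in\mathcal K$ does so for all $T$. This means that
$$
dd^c\psi+\kappa\psi\omega\geq 1_K\,\omega
$$
as currents. So $\psi$ agrees almost everywhere with a psh function which is not identically zero. This function is negative by the maximum principle.
\end{proof}

We now prove Proposition \ref{test} in cases ii) and iii). Since $\omega$ is not closed, we have to integrate by parts against forms of mixed type. The following pointwise lemma controls them.

\begin{lemma}\label{pointwise}
Let $t>0$, let $\sigma\geq t\omega$ be a real $(1,1)$-form and let $\Sigma=\sigma+2t(\alpha+\overline\alpha)$. For a real $1$-form $\xi$ put
$$
m_k=\sigma^k\wedge\omega^{n-k},\qquad S_k=\Sigma^k\wedge\Omega^{n-1-k},\qquad Q_k(\xi)=i\xi^{1,0}\wedge\xi^{0,1}\wedge S_k .
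$$
Then $m_k\leq\Sigma^k\wedge\Omega^{n-k}\leq Cm_k$ for $0\leq k\leq n$. For $0\leq k\leq n-1$ and all real $1$-forms $\xi,\zeta$ we have $|S_k|\leq Cm_k$, $Q_k(\xi)\geq0$ and
\begin{equation}\label{mixed}
|\xi\wedge\zeta\wedge S_k|\leq C|\zeta|\,\big(Q_k(\xi)\,m_k\big)^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Expand $\Sigma^k\wedge\Omega^{n-k}$ and $Q_k(\xi)$ in powers of $\alpha$ and $\overline\alpha$. By type, only products of $\alpha^r\wedge\overline\alpha^r$ with semipositive $(1,1)$-forms survive, and these are non-negative. Keeping the terms with $r=0$ gives $\Sigma^k\wedge\Omega^{n-k}\geq m_k$ and
$$
Q_k(\xi)\geq i\xi^{1,0}\wedge\xi^{0,1}\wedge\sigma^k\wedge\omega^{n-1-k}.
$$
Write $\omega=i\sum dz_p\wedge d\overline z_p$ and $\sigma=i\sum\lambda_p\,dz_p\wedge d\overline z_p$, where $\lambda_1\geq\dots\geq\lambda_n\geq t$. Then $m_k$ is comparable to $\lambda_1\cdots\lambda_k$. The form $\Sigma^k$ is a sum of terms $t^j\sigma^{k-j}\wedge\gamma_j$ with $|\gamma_j|\leq C$. Hence $|\Sigma^k|\leq Cm_k$, which gives the upper bounds for $\Sigma^k\wedge\Omega^{n-k}$ and $S_k$.

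For $k\leq n-1$ let $\mu_p$ be the product of the $k$ largest $\lambda_l$ with $l\neq p$. A monomial of $\sigma^{k-j}$ containing the index $p$ is annihilated by $dz_p$ and by $d\overline z_p$. Since all $\lambda_l\geq t$, it follows that $|dz_p\wedge S_k|+|d\overline z_p\wedge S_k|\leq C\mu_p$. So, if $\xi^{1,0}=\sum\xi_pdz_p$, the left hand side of \eqref{mixed} is at most $C|\zeta|\sum|\xi_p|\mu_p$. Finally $\sum|\xi_p|^2\mu_p\leq CQ_k(\xi)$ and $\mu_p\leq Cm_k$.
\end{proof}

Here and in Section 4 we fix a smooth non-decreasing function $\eta:\R\to[0,1]$ which vanishes on $(-\infty,-M-2]$ and equals $1$ on $[-M-1,\infty)$.

\begin{proof}[Proof of Proposition \ref{test} in cases ii) and iii)]
In case iii) put $\beta=0$.

\smallskip\noindent{\em The equation.}
Choose $\delta,s\in(0,\frac12)$ such that
\begin{equation}\label{small}
\delta\int|dd^cT|+s\int(\beta+2\omega)\wedge T\leq1 .
\end{equation}
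Let $R$ be a regular value of $\rho$ and put $D=\{\rho\leq R\}$ and $\underline u=s(\rho-R)$. We take $R$ so large that $\underline u\leq-M-2$ on $\supp T$ and on a fixed compact neighbourhood $K'$ of $K$. In case iii) let $t=2s$. In case ii), $t\in(0,2s]$ will be chosen below. In both cases $b=s\beta+t\omega$ satisfies $b+dd^c\underline u\geq\frac t2\omega$. Hence for every $N>0$ the function $\underline u$ is a subsolution of
\begin{equation}\label{MA}
\tau^n=(t/2)^ne^{Nu}+f\,\eta(u),\qquad\tau=b+dd^cu>0,\qquad u|_{\del D}=0 .
\end{equation}
Let $u$ be a solution given by Theorem \ref{dirichlet}. The right hand side of \eqref{MA} is strictly increasing in $u$, so $u\geq\underline u$ by the maximum principle. At an interior maximum of $u$ we have $(t/2)^ne^{Nu}\leq b^n$. Thus, once $t$ is fixed, we can take $N$ so large that
$$
u\leq\delta\qquad\hbox{and}\qquad e^{-N\delta}\int_D|\underline u|\leq1 .
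$$
Put $v=\max(-u-\delta,0)$ and extend $v$ and $\tau$ by zero outside $D$. Then $v$ is Lipschitz, $v\leq|\underline u|$, and $v$ is supported in the compact subset $D'=\{\underline u\leq-\delta\}$ of the interior of $D$. Property (1) is immediate. Property (2) follows from \eqref{small}, because $|u+v|\leq\delta$ on $D$. Moreover
\begin{equation}\label{energy}
\int v\,\tau^n\leq1+E .
\end{equation}

\smallskip\noindent{\em Proof of (3).}
We use Lemma \ref{pointwise} with $\sigma=\tau+t\omega$. The form $\Sigma=s\beta+2t\Omega+dd^cu$ is closed, and so is $S_k$. Let $1\leq p\leq n$ be an integer and let $I=\int_{\{v>0\}}v^{p-1}Q_k(du)$. By Stokes' theorem and \eqref{mixed},
$$
\int v^{p+1}m_k\leq\int v^{p+1}d\theta\wedge S_k=(p+1)\int v^p\,du\wedge\theta\wedge S_k\leq C\Big(I\int v^{p+1}m_k\Big)^{1/2}.
$$
Stokes' theorem for $v^pd^cu\wedge S_k$ gives $pI=\int v^p\,dd^cu\wedge S_k$. Since $\beta\wedge S_k$ and $\Omega\wedge S_k$ are non-negative, $dd^cu\wedge S_k\leq\Sigma\wedge S_k\leq Cm_{k+1}$. Therefore
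\begin{equation}\label{hardy}
\int v^{p+1}m_k\leq C\int v^p\,dd^cu\wedge S_k\leq C\int v^p\,m_{k+1}.
\end{equation}
Taking $p=n-k$ for $k=0,\dots,n-1$ in turn, we obtain
\begin{equation}\label{chain}
\int v^{n+1}+\int v^2m_{n-1}\leq C\int v\,dd^cu\wedge S_{n-1}.
\end{equation}
In case iii) we have, by type,
$$
dd^cu\wedge S_1=(\tau-t\omega)\wedge(\tau+t\omega)\leq\tau^2 .
$$
In case ii) we have $dd^cu\wedge S_{n-1}\leq C\sigma^n\leq C(\tau^n+nt\,m_{n-1})$. Cover $D'$ by finitely many coordinate balls in the interior of $D$. On each of them choose a smooth function $h$ with $dd^ch\geq\beta+2\omega$. Then $0\leq\sigma\leq dd^c(u+h)$ and $\underline u\leq u\leq1$. By the Chern--Levine--Nirenberg inequality, $\int v\,m_{n-1}$ has a bound independent of $t$ and $N$. We choose $t$ so small that $nt\int v\,m_{n-1}\leq1$.

In both cases \eqref{energy} now shows that the left hand side of \eqref{chain} is at most $C(1+E)$. Since $\tau\leq\sigma$, this gives (3).

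\smallskip\noindent{\em Proof of (4).}
Let $\chi$ be a cut-off function supported in $K'$. By Stokes' theorem,
\begin{equation}\label{local}
\int\chi^2e^u\,dd^cu\wedge S_k=-\int\chi^2e^uQ_k(du)-2\int\chi e^u\,d\chi\wedge d^cu\wedge S_k .
\end{equation}
By \eqref{mixed} the right hand side is at most $C\int|d\chi|^2e^um_k$. Since $m_{k+1}\leq\Sigma\wedge S_k$ and $|S_k|\leq Cm_k$, we get
$$
\int\chi^2e^um_{k+1}\leq C_K\int(\chi^2+|d\chi|^2)\,e^um_k .
$$
Iterating with fixed nested cut-off functions and using $u\leq1$ gives $\int_Ke^um_{n-1}\leq C_K$. As $1\leq e^{u+2}+v^2$, (4) follows from this and the bound for $\int v^2m_{n-1}$.
\end{proof}

\section{Complete K\"ahler manifolds}
In this section $\omega=d\theta$ is a complete K\"ahler form with $|\theta|\leq A$. We have no exhaustion with controlled Levi form, so we cannot prescribe boundary values. Instead we look for solutions which vanish outside a set of finite volume. The barrier comes from Gromov's line bundles \cite{G}, also used in \cite{CW}, through the relation between Bergman kernels and envelopes studied by Berman \cite{Be} on compact manifolds.

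\begin{lemma}\label{barrier}
Let $Y\subset X$ be compact and let $t,M'>0$. There is a $t\omega$-psh function $w$ with values in $[-M',0]$ such that $w=-M'$ on $Y$ and $\{w<0\}$ has finite volume.
\end{lemma}
\begin{proof}
The connection $d-i\theta$ makes the trivial Hermitian line bundle into a holomorphic line bundle $L$ with curvature form $\omega$. Let $H_k$ be the Hilbert space of $L_2$ holomorphic $n$-forms with values in $L^k$. Let $B_k=\sum|s_i|^2$, where $\{s_i\}$ is an orthonormal basis of $H_k$. Since $\omega$ is complete, $k^{-n}B_k$ converges locally uniformly to a constant $c_n>0$; see \cite[Theorem 6.1.1]{MM}, whose curvature assumption is automatic for the twisting bundle $K_X$.

Choose finitely many charts onto $\{|z|<2\}$ such that the sets $\{|z|<\frac12\}$ cover $Y$. For an integer $N$, let $H'_k\subset H_k$ consist of the forms vanishing to order at least $Nk$ at the centres, and define $B'_k\leq B_k$ accordingly. Then
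$$
\int(B_k-B'_k)=\mathrm{codim}\,H'_k=O(k^n).
$$
By Fatou's lemma, the set $V$ on which $k^{-n}B'_k\to0$ has finite volume.

Let $w_0$ be the upper semicontinuous regularization of $\limsup k^{-1}\log B'_k$. It is $\omega$-psh or identically $-\infty$. It is non-positive, and it vanishes outside $V$. In one of the chosen charts take a holomorphic frame of $L$ with squared norm $e^{-h}$. The Schwarz lemma and the bound $B_k=O(k^n)$ give
$$
w_0\leq\max_{|z|\leq1}h-\min_{|z|\leq1}h-N\log4\qquad\hbox{on }\{|z|<\tfrac12\}.
$$
For $N$ large, $w=\max(tw_0,-M')$ has the required properties.
\end{proof}

The next lemma is a special case of results of Di Nezza and Trapani \cite{DT}, stated there for compact manifolds. We include a local proof.

\begin{lemma}\label{contact}
Let $u\leq0$ be a bounded $t\omega$-psh function, $\tau=t\omega+dd^cu$ and $S_k=\tau^k\wedge\omega^{n-1-k}$. Then the measures $dd^cu\wedge S_k$ and $du\wedge d^cu\wedge S_k$ vanish on $Z=\{u=0\}$.
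\end{lemma}
\begin{proof}
Put $m_k=\tau^k\wedge\omega^{n-k}$. The functions $u_\varepsilon=\max(u,-\varepsilon)$ tend to $0$ uniformly, and they agree with $u$ on the plurifine open set $\{u>-\varepsilon\}\supset Z$. Hence
$$
1_Z\,du\wedge d^cu\wedge S_k\leq du_\varepsilon\wedge d^cu_\varepsilon\wedge S_k\to0,\qquad
1_Z\,m_k\leq(t\omega+dd^cu_\varepsilon)^k\wedge\omega^{n-k}\to t^k\omega^n .
$$
Let $x\in Z$ be a point of density of $Z$. In a chart, the functions $r^{-2}u(x+rz)$ are non-positive, vanish at $z=0$ and have Levi forms bounded below. They are therefore precompact in $L_{1,\mathrm{loc}}$. They tend to $0$ locally in measure as $r\to0$, hence also in $L_{1,\mathrm{loc}}$. It follows that $\tau_\ac=t\omega$ almost everywhere on $Z$. By Lemma \ref{ac}, $m_k\geq t^k\omega^n$ on $Z$. So equality holds for all $k$, and $dd^cu\wedge S_k=m_{k+1}-tm_k$ vanishes on $Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{test} in case i)]
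Choose $t\in(0,1]$ with $t\int f\leq1$. Let $w$ be given by Lemma \ref{barrier} for $Y=\supp T$ and $M'=M+2$. Consider the family of $t\omega$-psh functions $u$ satisfying
$$
w\leq u\leq0,\qquad(t\omega+dd^cu)^n\geq f\,\eta(u)\,\omega^n .
$$
It contains $w$, and it is stable under maxima and under regularized increasing limits. By Choquet's lemma it has a largest element $u$. Put $v=-u$ and $G=\{u<0\}$, and let $\tau$, $m_k$, $S_k$ be as in Lemma \ref{contact} and its proof. The set $G$ is open and has finite volume.

We claim that $\tau^n=f\eta(u)\,\omega^n$ on $G$. On a small ball in $G$, the Dirichlet problem for this equation with continuous boundary values has a bounded solution \cite{Ce}. Let the boundary values decrease to $u$. Since $\eta$ is non-decreasing, the comparison principle shows that the solutions decrease to a solution $u'\geq u$. Extended by $u$ outside the ball, $u'$ is $t\omega$-psh. If the ball is small then $u'\leq0$, by the maximum principle applied to the sum of $u'$ and a local potential of $t\omega$. So $u'$ belongs to the family, and $u'=u$. This proves the claim, and in particular $\int v\,m_n\leq E$.

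By completeness there are compactly supported functions $0\leq\chi_j\leq1$, increasing to $1$, with $\sup|d\chi_j|\to0$. The identity \eqref{local} holds in the present setting, and by Lemma \ref{contact} all its terms are carried by $G$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{finite}
\int_G\chi^2e^u\,m_{k+1}\leq\int_G\big(t\chi^2+C|d\chi|^2\big)e^u\,m_k
\end{equation}
for every cut-off function $\chi$. Take $\chi=\chi_j$. Since $u$ is bounded and $m_0(G)<\infty$, we find by induction that $m_k(G)<\infty$ for all $k$.

We can now repeat the proof of \eqref{hardy} with the factor $\chi_j^2$ inserted. The currents $S_k$ are closed and positive, so the ordinary Cauchy--Schwarz inequality replaces \eqref{mixed}. With $I_j=\int\chi_j^2v^{p-1}du\wedge d^cu\wedge S_k$, the two integrations by parts give
\begin{align*}
\int\chi_j^2v^{p+1}m_k&\leq CI_j+C\int_G|d\chi_j|\,v^{p+1}m_k,\\
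I_j&\leq C\int v^p\,m_{k+1}+C\int_G|d\chi_j|^2v^{p+1}m_k .
\end{align*}
The integrals over $G$ tend to zero, because $v$ is bounded and $m_k(G)<\infty$. Hence $\int v^{p+1}m_k\leq C\int v^pm_{k+1}$, and consequently
$$
\int v^{n+1}+\int v^2m_{n-1}\leq C\int v\,m_n\leq CE .
$$
As in Section 3, \eqref{local} gives $\int_Ke^um_{n-1}\leq C_K$, and therefore $m_{n-1}(K)\leq C_K(1+E)$. Finally $\int\tau\wedge T=t\int f-\int v\,dd^cT$. By Lemma \ref{ac}, the function $v$ and the form $\tau_\ac$ satisfy (1)--(4).
\end{proof}

This completes the proof of Theorem \ref{main}. One consequence is a positive answer to the question in \cite{CW} on the Bergman map.

\begin{cor}\label{jets}
On a complete $d$-bounded K\"ahler manifold, $L_2$ holomorphic $n$-forms realize arbitrary finite jets at any finite set of points. In particular the Bergman map is an injective immersion.
\end{cor}
\begin{proof}
The function $W=-\log(1-\psi)$ is psh, and $dd^cW\geq\kappa|\psi|(1+|\psi|)^{-1}\omega$. For every $m>0$ the function $e^{-mW}$ is locally integrable and at least $1$. Let $\ell\leq0$ be compactly supported, smooth off the given points, and equal to a large multiple of $\log|z|$ near each of them. Since $|\psi|$ is locally bounded away from zero, $mW+\ell$ is strictly psh on $X$ for $m$ large.

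Let $s$ be a compactly supported $(n,0)$-form, holomorphic near the points, with the given jets. By the $L_2$ existence theorem on complete K\"ahler manifolds \cite[Theorem 5.1]{De1}, there is $s'$ with $\delbar s'=\delbar s$ and $\int|s'|^2e^{-mW-\ell}<\infty$. Then $s-s'$ is the required form.
\end{proof}

\section{Comparable K\"ahler metrics}

\begin{theorem}\label{comparable}
Let $\Omega$ be a bounded and $d$-bounded taming form on $X$, and suppose that $(X,g)$ has uniform charts. The following are equivalent:
\begin{itemize}
\item[a)] $X$ has a smooth psh exhaustion;
\item[b)] $X$ has a K\"ahler metric $g'\geq g$;
\item[c)] $X$ has a complete $d$-bounded K\"ahler metric comparable to $g$;
\item[d)] $X$ has a smooth exhaustion $\Phi$ with $d\Phi$ bounded and $dd^c\Phi$ comparable to $\omega$.
\end{itemize}
These conditions always hold if $n=2$ or if $\Omega$ is K\"ahler.
\end{theorem}
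\begin{proof}
Clearly d) implies a) and c), and c) implies b). If $\Omega$ is K\"ahler then b) holds. Suppose that a) or b) holds, or that $n=2$. In view of \eqref{rho}, Theorem \ref{main} applies. The function $\varphi=-\log(-\psi)$ satisfies $dd^c\varphi\geq\kappa\omega$. We obtain d) by a uniform version of the gluing argument of B\l ocki and Ko\l odziej \cite{BK}.

In the charts $z_j$ of Section 2, for $|z|<4$ and $0<r<1$, put
$$
\varphi_j^r(z)=\sup_{|a|\leq r}\varphi(z+a).
$$
A supremum of translates keeps a lower bound for the Levi form by a constant form. Hence $dd^c\varphi_j^r\geq\kappa'\,dd^c|z|^2$, with $\kappa'>0$ independent of $j$ and $r$. For fixed $z$ the function $h(l)=-\sup_{|a|\leq e^{-l}}\psi(z+a)$ is positive and concave for $l>0$, so $h(l)/l$ is non-increasing. This gives the uniform estimate
\begin{equation}\label{loglog}
0\leq\varphi_j^{r'}-\varphi_j^r\leq\log\frac{\log r}{\log r'}\qquad(0<r<r'<1).
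\end{equation}

For $\delta$ small, let $\varphi_j$ be the convolution of $\varphi_j^\delta$ with a standard mollifier of radius $\delta/2$, defined on $\{|z_j|<3\}$. On the ball of radius $\delta/2$ about $z$, the values of $\varphi_j^\delta$ lie between $\varphi_j^{\delta/2}(z)$ and $\varphi_j^{2\delta}(z)$. So $\varphi_j^{\delta/2}\leq\varphi_j\leq\varphi_j^{2\delta}$. By \eqref{loglog}, each derivative of $\varphi_j$ of positive order has a bound depending on $\delta$ but not on $j$. A ball of radius $2\delta$ in one chart lies in a ball of radius $2\Lambda\delta$ in an overlapping chart. On overlaps we therefore have
$$
\varphi_j\leq\varphi_k^{2\Lambda\delta}\leq\varphi_k+\log\frac{\log(\delta/2)}{\log(2\Lambda\delta)} ,
$$
and the last term tends to $0$ with $\delta$.

Fix a smooth function $\chi:\C^n\to[-1,0]$, equal to $0$ for $|z|\leq1$ and to $-1$ for $|z|\geq2$. Choose $\varepsilon>0$ with $\varepsilon\,dd^c\chi\geq-\frac12\kappa'\,dd^c|z|^2$. Then choose $\delta$ so that $|\varphi_j-\varphi_k|\leq\varepsilon/4$ on all overlaps. Let $\Phi$ be the regularized maximum, with parameter $\varepsilon/4$, of the functions $\varphi_j+\varepsilon\chi(z_j)$ \cite[Lemma I.5.18]{De2}.

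Where $|z_j|\geq2$, the $j$-th function lies at least $3\varepsilon/4$ below another one and does not contribute. Thus $\Phi$ is smooth on $X$. The regularized maximum is convex and non-decreasing, and its first derivatives sum to $1$. So $dd^c\Phi$ is at least a positive constant times $\omega$. The covering has bounded multiplicity, so $d\Phi$ and $dd^c\Phi$ are bounded.

Finally, if $|z_j(x)|<1$ then $\Phi(x)\geq\varphi_j^{\delta/2}(x)=-\log\inf_B|\psi|$, where $B$ is the coordinate ball of radius $\delta/2$ about $x$. Since $\psi\in L_{n+1}(X)$ and the volume of $B$ is bounded below, this infimum tends to $0$ as $x\to\infty$. Hence $\Phi$ is an exhaustion.
\end{proof}

\begin{cor}\label{stein}
Suppose that the conditions of Theorem \ref{comparable} hold. Then $X$ is Stein and has a bounded strictly psh exhaustion. The reduced $L_2$-cohomology of $g$ vanishes in all degrees other than $n$. The Bergman metric is comparable to $g$, and so is a complete K\"ahler--Einstein metric.
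\end{cor}
\begin{proof}
By d) and Grauert's theorem $X$ is Stein. Fix $\varepsilon>0$ small. For $x\in X$, the function $\psi_x=-e^{-\varepsilon(\Phi-\Phi(x))}$ is a bounded exhaustion satisfying \eqref{eigen}, with a constant independent of $x$. Reduced $L_2$-cohomology is the same for comparable metrics, so its vanishing follows from c) and \cite{G}.

On the chart centred at $x$, the function $|\psi_x|$ lies between two positive constants independent of $x$. Run the proof of Corollary \ref{jets} with $\psi_x$ and the metric $dd^c\Phi$. It realizes every $1$-jet of norm one at $x$ by a holomorphic $n$-form of uniformly bounded $L_2$ norm. Together with the Cauchy estimates, this shows that the Bergman volume form $B$ is comparable to $\omega^n$, and that $\omega_B=dd^c\log B$ is comparable to $\omega$. It also shows that $B$ and $\omega_B$ have uniformly bounded derivatives of all orders on $\{|z_j|<4\}$.

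By the theorem of Cheng and Yau for complete K\"ahler manifolds of bounded geometry \cite{CY}, the equation $(\omega_B+dd^cu)^n=e^uB$ has a solution with $\omega_B+dd^cu$ comparable to $\omega_B$. This metric is K\"ahler--Einstein.
\end{proof}

\begin{cor}\label{covers}
Let $X$ be a covering of a compact complex manifold with a taming symplectic form, and suppose that the lifted form is $d$-bounded. Then the conditions of Theorem \ref{comparable} and the conclusions of Corollary \ref{stein} hold. In particular the universal covering of a K\"ahler hyperbolic manifold is Stein.
\end{cor}
\begin{proof}
A compact complex manifold with a taming symplectic form admits a K\"ahler metric \cite[Corollary 2]{CZ}. A multiple of its lift satisfies b). The last statement does not need \cite{CZ}.
\end{proof}

\section{Taming forms with no comparable K\"ahler metric}
Both counterexamples rest on the fact that a bound for $F_{\overline z}$ does not give a bound for $F_z$. Indeed, if $F(z)=z\,p(\log|z|^2)$ with $p$ real valued, then
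\begin{equation}\label{beurling}
|F_{\overline z}|=|p'|,\qquad F_z=p+p' .
\end{equation}
For $F\in C^\infty(\C)$ we define a Hermitian form on $\C^2$ by
$$
\omega_F=i\,dz\wedge d\overline z+i\,e\wedge\overline e,\qquad e=dw+F_z\,dz .
$$

\begin{lemma}\label{average}
Let $F_z=o(|z|)$ at infinity and let $L\geq1$. Suppose that for arbitrarily large $R$ there is a K\"ahler form $\gamma$ on $\{|z|<R,\ |w|<R\}$ with $L^{-1}\omega_F\leq\gamma\leq L\omega_F$. Then any two values of $F_z$ differ by at most $2L^2$.
\end{lemma}
\begin{proof}
Write $\gamma=i(a\,dz\wedge d\overline z+b\,dz\wedge d\overline w+\overline b\,dw\wedge d\overline z+h\,dw\wedge d\overline w)$. Expressing $\gamma$ in the coframe $dz,e$ gives
$$
L^{-1}\leq h\leq L,\qquad|b-hF_z|\leq L .
$$
For $z$ in a compact set, $a$ and $b$ are bounded independently of $w$ and $R$. Since $\gamma$ is closed, $h_z=b_w$ and $b_{\overline z}=a_{\overline w}$. Average these equations in $w$ against a bump function of integral one at scale $R$. Their right hand sides become $O(1/R)$, locally uniformly in $z$.

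Along a subsequence, the averages of $h$ and $b$ therefore converge weakly to a constant $h_0\geq L^{-1}$ and an entire function $b_0$, with $|b_0-h_0F_z|\leq L$. By Liouville's theorem $b_0$ is constant, and so $|F_z-b_0/h_0|\leq L^2$.
\end{proof}

\begin{theorem}\label{bidisc}
For every $n\geq2$ the polydisc $\Delta^n$ carries a bounded and $d$-bounded taming form whose metric $g$ is complete and is not comparable to any K\"ahler metric on $\Delta^n$.
\end{theorem}
\begin{proof}
It is enough to treat $n=2$, since we may then take a product with Poincar\'e discs and restrict to a slice. For each integer $k\geq1$ let $F_k(z)=z\,p_k(\log|z|^2)$, where $p_k$ is smooth, equals $k$ near $-\infty$, vanishes on $[0,\infty)$ and satisfies $|p_k'|\leq\frac1{10}$. Let $(k_j)$ be a sequence in which each $k$ occurs infinitely often. Let $z_j$ be automorphisms of $\Delta$ such that the discs $\{|z_j|<\frac12\}$ are disjoint.

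Given small numbers $r_j\to0$, define $f:\Delta\to\C$ to be $r_jF_{k_j}(z_j/r_j)$ on the $j$-th disc and zero elsewhere. Let $0\leq\chi(w)\leq1$ be smooth, supported in $\{|w|<\frac12\}$ and equal to $1$ on $\{|w|\leq\frac14\}$. Put
$$
\Psi(z,w)=(z,W),\qquad W=w+\chi(w)f(z),\qquad\Omega=\Psi^*\Omega_P,
$$
where $\Omega_P$ is the K\"ahler form of the product Poincar\'e metric $g_P$. If the $r_j$ are small enough, $\Psi$ is a diffeomorphism of $\Delta^2$. It is the identity outside the sets $U_j=\{|z_j|<\frac12,\ |w|<\frac12\}$, which it preserves.

On $U_j$ use $z=z_j$ as first coordinate and put
$$
e=\del W=(1+\chi_wf)\,dw+\chi f_z\,dz .
$$
We have $f=O(r_j)$ and $f_z=O(1)$, with constants depending on $k_j$. Also $|f_{\overline z}|\leq\frac1{10}$ by \eqref{beurling}. So, for $r_j$ small,
$$
\delbar W=\chi_{\overline w}f\,d\overline w+\chi f_{\overline z}\,d\overline z=\varepsilon_1\overline e+\varepsilon_2\,d\overline z,\qquad|\varepsilon_1|^2+|\varepsilon_2|^2\leq\tfrac1{16}.
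$$
Now $\Omega=iP_1\,dz\wedge d\overline z+iP_2\,dW\wedge d\overline W$ with $1\leq P_1,P_2\leq2$. It follows that $\Omega$ is taming and that $\omega$ is comparable to $i\,dz\wedge d\overline z+i\,e\wedge\overline e$. Likewise $g$ is comparable to $\Psi^*g_P$. The constants in both comparisons are absolute. Hence $g$ is complete, and $\Omega$ is bounded and $d$-bounded.

Suppose that some K\"ahler metric is comparable to $g$. Restrict it to $\{|z_j|<\frac14,\ |w|<\frac14\}$, dilate both coordinates by $1/r_j$ and multiply the metric by $r_j^{-2}$. Letting $j\to\infty$ with $k_j=k$, we see that $F_k$ satisfies the hypothesis of Lemma \ref{average}, with $L$ independent of $k$. But $(F_k)_z$ takes the values $0$ and $k$, which is a contradiction for $k>2L^2$.
\end{proof}

\begin{ex}\label{plane}
{\em Let $F(z)=z\,p(\log|z|^2)$, where $p$ is smooth, vanishes on $(-\infty,0]$, and satisfies $0\leq p'\leq\frac1{10}$, with $p'=\frac1{10}$ on $[1,\infty)$. Let $\Omega$ be the pull-back of the standard form of $\C^2$ by $(z,w)\mapsto(z,w+F(z))$. Its $(1,1)$-part is $\omega_F-i|F_{\overline z}|^2dz\wedge d\overline z$, so $\Omega$ is a bounded taming symplectic form. Since $F_z$ is Lipschitz, the coordinates
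$$
\big(z-z_0,\ w-w_0+F_z(z_0)(z-z_0)\big)
$$
are uniform charts. By \eqref{beurling}, $F_z$ is unbounded and grows logarithmically. So, by Lemma \ref{average}, no K\"ahler metric on $\C^2$ is comparable to $g$. Here condition a) of Theorem \ref{comparable} holds, and the only hypothesis which fails is $d$-boundedness.}
\end{ex}

\end{document}
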